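\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Wg}{\mathrm{Wg}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dv}{\mathrm{div}}

\title{Equidistribution in total variation of words in Haar-distributed orthogonal and unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a word in independent Haar-distributed elements of $SO(N)$ or $SU(N)$ approaches the Haar measure in total variation as $N\to\infty$ if and only if it is not a proper power. The convergence is at a polynomial rate. Several such words, distinct up to conjugation and inversion, have spectra which are asymptotically independent in the same sense.

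The proof combines the topological expansion for traces of Haar-distributed matrices with an integration by parts, built from an approximate right inverse of the matrix of Fox derivatives.
\end{abstract}

\section{Introduction}

If a nontrivial word $w$ in a free group is evaluated at independent Haar-distributed matrices, the eigenvalues of the result become uniformly distributed on the circle \cite{Voi}. The fluctuations depend on the word only slightly. When $w$ is not a proper power, the traces of its powers have the same Gaussian limit as those of one Haar-distributed matrix. This follows from second-order freeness: see \cite{MSS,Rad} for unitary matrices and \cite{Red,MPo,MP2} for orthogonal ones.

One may then ask whether any statistic at all can distinguish such a word from a Haar-distributed matrix when $N$ is large. This is the counterpart for compact Lie groups of the probabilistic Waring problem for finite simple groups, where equidistribution in total variation is proven for the commutator in \cite{GS} and for products of two words in disjoint letters in \cite{LST}. For the commutator and other surface words, the formula of Frobenius gives the density explicitly (see \cite{PBN} for the resulting eigenvalue statistics). For a general word, the expected values of stable characters are expanded over surfaces in \cite{MP1,MP2}, and representations of quasi-exponential dimension are reached in \cite{MdS,CGV}. Expansions for smooth multi-trace statistics are given in \cite{CN}. The closest work to ours is \cite{AG,AGL}, where it is shown that a convolution power of the law of $w$ on $SU(N)$, of an order depending on $w$, has bounded density. None of these results controls the law of an arbitrary word on all events. To our knowledge even its local eigenvalue statistics have not been determined.

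We settle the question for the orthogonal and unitary groups. If $w$ is not a proper power and $U_1,\ldots,U_r$ are independent and Haar-distributed in $G=SO(N)$ or $SU(N)$, then
\[
\sup_{B\subseteq G}\left|\mathbb{P}\left(w(U_1,\ldots,U_r)\in B\right)-\mathrm{Haar}(B)\right|\leq C_wN^{-1/20}.
\]
Theorem~\ref{thm:main} is a joint form of this statement for any number of words, which may exceed the number of matrices. It shows, for example, that the spectra of $U_1$, $U_2$, $U_1U_2$ and $U_1U_2U_1^{-1}U_2^{-1}$ are asymptotically independent in total variation. We do not claim that the exponent is sharp, and we do not treat the symplectic groups.

The idea we take from Redelmeier \cite{Red} is to write an expected product of traces as a sum over possibly nonorientable surfaces with two kinds of vertices, and to bound each term by its Euler characteristic. We make this bound uniform in the length of the words, grouping parallel edges as in the diagram counts of \cite{FS}. We then use it to estimate the divergence of a vector field which moves the value of the word in a prescribed direction. Integrating by parts against such a field is the basic device of Malliavin calculus (see \cite{NP} for its use in total variation), and our final step is the heat kernel form of Stein's method, as in \cite{Ful}. We also use the averaging argument of Powers \cite{Pow} and a theorem of Bordenave and Collins \cite{BC}. The new ingredients are the approximate inverse in Lemma~\ref{lem:inverse} and the cancellation in Lemma~\ref{lem:axis}.

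In Section~\ref{sec:notation}, we fix notation and state the results we quote. In Section~\ref{sec:moments}, we give the expansion and the uniform bound on moments of traces. In Section~\ref{sec:div}, we calculate and estimate the divergences of vector fields with coefficients in the group algebra. In Section~\ref{sec:words}, we construct the required vector fields and prove the main theorem and its corollaries.

\section{Notation}
\label{sec:notation}

The letters $C$ and $c_0$ denote positive constants which may change from line to line. They may depend on the fixed words under consideration, but never on $N$.

\subsection{Words}

Let $F$ be the free group on a finite set $\X$, and let $|g|$ be the reduced length of $g\in F$. We call $g$ a \emph{power} if $g=h^p$ for some $h\in F$ and $p\geq 2$. In particular, the identity is a power. We use the following standard facts (see \cite{LS}, Chapter~I).

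\begin{lemma}
\label{lem:free}
Two elements of $F$ which do not commute freely generate a free group. Two commuting elements which are not powers are equal or mutually inverse. If $v$ is not a power and $s\neq 0$, then the centralizer of $v^s$ is $\langle v\rangle$, and $g^{-1}vg$ commutes with $v$ only if $g\in\langle v\rangle$.
\end{lemma}

For $b=\sum_g b(g)g$ in the group algebra $\R[F]$, we let $\|b\|_1=\sum_g|b(g)|$, and we let $\len(b)$ be the largest length of an element of its support. For a matrix over $\R[F]$, we take the sum of $\|\cdot\|_1$ and the maximum of $\len$ over its entries. The norm $\|\cdot\|_1$ is then submultiplicative. We write $\lambda$ for the left regular representation, and note that $|b(g)|\leq\|\lambda(b)\|$.

\subsection{Fox Derivatives}

The Cayley tree of $F$ has an edge $(h,x)$ directed from $h$ to $hx$ for each $h\in F$ and $x\in\X$. We write $[g,g']$ for the geodesic from $g$ to $g'$, considered as a $1$-chain, and $\langle e,[g,g']\rangle\in\{0,\pm 1\}$ for the coefficient of the edge $e$ in it. We use the same notation for geodesic rays. An element $\gamma\neq 1$ acts on the tree as a translation along an axis, whose repelling end we denote by $\gamma^{-\infty}$.

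\begin{definition}
The \emph{Fox derivative} \cite{Fox} of $g\in F$ with respect to $x\in\X$ is
\[
\partial_xg=\sum_{h\in F}\langle(h,x),[1,g]\rangle\,h\in\R[F].
\]
\end{definition}

Each occurrence of $x$ in the reduced word $g$ contributes the prefix preceding it, and each occurrence of $x^{-1}$ contributes minus the prefix ending with it. We have $\partial_x(gh)=\partial_xg+g\,\partial_xh$.

\subsection{Matrices}

Throughout, $K$ is either $O(N)$ or $U(N)$, with $N\geq 4$. We let $G$ be its subgroup of determinant one, and $\g$ the Lie algebra of $G$. On matrices we use the inner product $\langle Y,Z\rangle=\mathrm{Re}\,\Tr(YZ^*)$ and its norm $|Y|$. The symbol $\|\cdot\|$ is reserved for operator norms. If $(T_i)$ is an orthonormal basis of $\g$, then direct calculation gives, for any matrix $Y$,
\begin{equation}
\label{eq:casimir}
\sum_iT_iYT_i=
\begin{cases}
\frac12\left(Y^T-\Tr(Y)I\right),&G=SO(N),\\[2pt]
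\frac1NY-\Tr(Y)I,&G=SU(N).
\end{cases}
\end{equation}

For a possible value $d$ of the determinant, let $K_d=\{U\in K:\det U=d\}$. This coset of $G$ carries a uniform probability measure $\sigma_d$. We will work on products
\[
\Omega=\prod_{x\in\X}K_{d_x}
\]
with the product measure, and all of our estimates will be uniform in the $d_x$. A point $U=(U_x)\in\Omega$ assigns a matrix $g(U)$ to each $g\in F$. We write $\Ad(g)$ for the orthogonal operator $Y\mapsto g(U)Yg(U)^{-1}$ on $\g$, and extend $\Ad$ linearly to $\R[F]$ and entrywise to matrices over $\R[F]$.

We identify each tangent space of $\Omega$ with $\g^\X$, writing $D_{x,Y}$ for the derivative along $U_x\mapsto e^{sY}U_x$. These vector fields have no divergence, and the Laplacian is $\Delta=\sum_{x,i}D_{x,T_i}^2$. The product rule gives
\begin{equation}
\label{eq:derivative}
D_{x,Y}\,g(U)=\left(\Ad(\partial_xg)Y\right)g(U).
\end{equation}

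\begin{lemma}
\label{lem:compare}
If a nonnegative function of $U$ depends only on the operators $\Ad(x)$, $x\in\X$, then its expectation on $\Omega$ is at most $2^{|\X|}$ times its expectation under the Haar measure on $K^\X$.
\end{lemma}
\begin{proof}
In the orthogonal case, $\Omega$ has Haar measure $2^{-|\X|}$. In the unitary case, multiplying the $U_x$ by independent uniform phases produces the Haar measure and leaves the $\Ad(x)$ unchanged.
\end{proof}

The Ricci curvature of $\Omega$ is at least $\kappa:=N/8$ (see \cite{AGZ}, Appendix~F). We use two consequences, the first from \cite{BGL}, Theorem~4.7.2, and the second from \cite{AGZ}, Section~4.4.

\begin{theorem}
\label{thm:curvature}
Let $P_t=e^{t\Delta}$. For a smooth function $f$ on $\Omega$,
\[
|\nabla P_tf|\leq\left(\frac{\kappa}{e^{2\kappa t}-1}\right)^{1/2}\sup|f|.
\]
A $\Lambda$-Lipschitz function on $\Omega$ exceeds its median by more than $s>0$ with probability at most $Ce^{-c_0Ns^2/\Lambda^2}$.
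\end{theorem}

The next statement follows from the strong asymptotic freeness of the matrices $U_x\otimes\overline{U}_x$ on the orthogonal complement of their fixed vector. This is proven in \cite{BC} for both $U(N)$ and $O(N)$, and the complement contains $\g$.

\begin{theorem}[Bordenave, Collins]
\label{thm:strong}
Let $b\in\R[F]$ and $\epsilon>0$. Under the Haar measure on $K^\X$, we have $\|\Ad(b)\|\leq\|\lambda(b)\|+\epsilon$ with probability tending to one as $N\to\infty$.
\end{theorem}

\subsection{The Weingarten Calculus}

For pairings $\pi,\pi'$ of $2n$ points, let $\#(\pi\vee\pi')$ be the number of loops they form together. Then $\mathrm{dist}(\pi,\pi')=n-\#(\pi\vee\pi')$ is a metric, since it is half the length of the permutation $\pi\pi'$ as a product of transpositions.

Consider a product of $2n$ entries of a Haar-distributed $U\in K$, some of them conjugated. In the orthogonal case we call every pairing of the factors \emph{allowed}. In the unitary case a pairing is allowed if each pair contains exactly one conjugated factor. Let $\Wg$ be the inverse of the matrix $\left(N^{\#(\pi\vee\pi')}\right)$ indexed by the allowed pairings. We will only need $N\geq 4n^2$, where this inverse exists by Lemma~\ref{lem:wg}.

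\begin{theorem}[Collins, \'{S}niady \cite{CS}]
\label{thm:wg}
The expectation of the product is $\sum\Wg(\pi_+,\pi_-)$, where the sum is over allowed pairings $\pi_+$ and $\pi_-$ such that factors paired by $\pi_+$ have equal row indices and factors paired by $\pi_-$ have equal column indices. A product of an odd number of entries has expectation zero.
\end{theorem}

Sharper estimates than the following are available \cite{CM}, but it is sufficient here.

\begin{lemma}
\label{lem:wg}
If $N\geq 4n^2$, then $|\Wg(\pi,\pi')|\leq 2N^{-n}(4n^2/N)^{\mathrm{dist}(\pi,\pi')}$.
\end{lemma}
\begin{proof}
Since $N/4n^2\geq 1$ and $\mathrm{dist}$ is a metric, the norm
\[
\|B\|_*=\max_\pi\sum_{\pi'}|B(\pi,\pi')|\,(N/4n^2)^{\mathrm{dist}(\pi,\pi')}
\]
is submultiplicative. The matrix to be inverted is $N^n(I+B)$, where $B$ has zero diagonal and other entries $N^{-\mathrm{dist}(\pi,\pi')}$. Summing over all pairings $\pi'$ gives $\sum_{\pi'}z^{\mathrm{dist}(\pi,\pi')}=\prod_{j=0}^{n-1}(1+2jz)$. With $z=1/4n^2$ we find $\|B\|_*\leq e^{1/4}-1<1/2$. So $I+B$ is invertible and $\|(I+B)^{-1}\|_*\leq 2$.
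\end{proof}

\section{Moments of Traces of Words}
\label{sec:moments}

In this section $U$ is Haar-distributed in $K^\X$. Let $\gamma_1,\ldots,\gamma_p$ be nontrivial cyclically reduced words of total length $\ell$. We write each word around a circle and give each letter two \emph{ends}. A letter $x$ begins with a row end and finishes with a column end, while for $x^{-1}$ the order is reversed. The $2\ell$ ends divide the circles into $2\ell$ \emph{gaps}. These alternate between \emph{letter gaps}, which lie inside a letter, and \emph{corner gaps}, which lie between consecutive letters.

\begin{definition}
A \emph{gluing} $\alpha$ is a choice, for each $x\in\X$, of allowed pairings $\pi_+^x$ of the row ends and $\pi_-^x$ of the column ends of the letters $x^{\pm 1}$. Here the letters $x^{-1}$ count as conjugated. The pairs of $\alpha$ form loops with the letter gaps, called \emph{letter vertices}, and loops with the corner gaps, called \emph{corner vertices}. The \emph{degree} of a vertex is the number of gaps it contains. If there are $V_{\mathrm{l}}$ letter vertices and $V_{\mathrm{c}}$ corner vertices, we let
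\[
\chi(\alpha)=V_{\mathrm{l}}+V_{\mathrm{c}}-\ell.
\]
\end{definition}

Taking a disc for each vertex and a strip for each pair, we obtain a surface with $p$ boundary circles and Euler characteristic $\chi(\alpha)$. It may be nonorientable in the orthogonal case. The following is the expansion of \cite{Red}, with the boundary circles left open.

\begin{proposition}
\label{prop:expansion}
For $N\geq\ell^2$,
\[
\E\prod_{j=1}^p\Tr\,\gamma_j(U)=\sum_\alpha N^{V_{\mathrm{c}}}\prod_{x\in\X}\Wg(\pi_+^x,\pi_-^x).
\]
Every vertex has degree at least two, so $\chi(\alpha)\leq 0$. The term of $\alpha$ is at most $2^{|\X|}(\ell^2/N)^{-\chi(\alpha)}$ in absolute value.
\end{proposition}
\begin{proof}
We expand the traces in matrix entries, so that each end carries an index and the two ends at a corner gap carry the same one. We then apply Theorem~\ref{thm:wg} to each $U_x$. A choice of indices is compatible with $\alpha$ exactly when it is constant on each corner vertex. There are $N^{V_{\mathrm{c}}}$ such choices, which gives the formula.

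A letter vertex of degree one would pair a row end with a column end. A corner vertex of degree one would require two cyclically consecutive letters to be mutually inverse. Neither is possible. Since there are $\ell$ gaps of each kind, $V_{\mathrm{l}},V_{\mathrm{c}}\leq\ell/2$.

The loops of $\pi_+^x\vee\pi_-^x$ are the letter vertices belonging to $x$. By Lemma~\ref{lem:wg}, the term of $\alpha$ is therefore at most
\[
2^{|\X|}N^{-(\ell/2-V_{\mathrm{c}})}(\ell^2/N)^{\ell/2-V_{\mathrm{l}}}\leq 2^{|\X|}(\ell^2/N)^{-\chi(\alpha)}.\qedhere
\]
\end{proof}

\begin{example}
The word $xyx^{-1}y^{-1}$ has a single gluing. It has two letter vertices of degree two and one corner vertex of degree four, so $\chi=-1$ and the surface is a torus with one hole. The expected trace is $N\cdot N^{-2}=1/N$.
\end{example}

\begin{proposition}
\label{prop:moments}
Let $\gamma_1,\ldots,\gamma_p$ be nontrivial elements of $F$ with total length at most $\ell$. If $N\geq 128\ell^8$, then
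\[
\left|\E\prod_{j=1}^p\Tr\,\gamma_j(U)\right|\leq 2^{|\X|+1}(2\ell)^{2p}.
\]
\end{proposition}
\begin{proof}
We may assume that the words are cyclically reduced and that their total length is exactly $\ell$. We count the gluings with $\chi(\alpha)=-h$.

The sum of $\deg-2$ over all vertices is $2h$, so the vertices of degree at least three contain at most $6h$ gaps. We mark these gaps. On each circle we also mark the corner gap before the first letter, together with the rest of its vertex. Cutting at the marked gaps divides the ends into at most $6h+2p$ arcs.

Each unmarked gap forms a vertex of degree two with another unmarked gap, so $\alpha$ takes the two ends adjacent to one of them to the two ends adjacent to the other. Hence $\alpha$ maps arcs onto arcs, preserving adjacency. It cannot map an arc to itself, as this would produce either a fixed end or a vertex of degree one. There are thus at most $3h+p$ pairs of arcs.

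List the ends circle by circle, starting from the first letter of each word. We can recover $\alpha$ one pair of arcs at a time. At each step, the first unpaired end begins an arc, and we specify its partner, the direction of the matching, and the length of the arc. This gives at most $2\ell\cdot 2\cdot\ell$ choices per step, and so at most $(4\ell^2)^{3h+p}$ gluings. By Proposition~\ref{prop:expansion}, the expectation is at most $2^{|\X|}(4\ell^2)^p\sum_{h\geq 0}(64\ell^8/N)^h$ in absolute value.
\end{proof}

\section{Divergences of Vector Fields}
\label{sec:div}

We now work on $\Omega$. The divergences we need are all expressed in terms of one function.

\begin{definition}
For $\gamma\in F$, let $c(\gamma)=\sum_i[T_i,\Ad(\gamma)T_i]\in\g$. We extend $c$ linearly to $\R[F]$.
\end{definition}

Writing $u=\gamma(U)$, equation~(\ref{eq:casimir}) gives
\begin{equation}
\label{eq:c}
c(\gamma)=
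\begin{cases}
\frac12\Tr(u)(u-u^{-1})-\frac12(u^2-u^{-2}),&G=SO(N),\\[2pt]
\Tr(u^{-1})u-\Tr(u)u^{-1},&G=SU(N).
\end{cases}
\end{equation}
In particular, $c(1)=0$, $|c(\gamma)|\leq 2N^{3/2}$, and $\Ad(g)c(\gamma)=c(g\gamma g^{-1})$.

\begin{lemma}
\label{lem:div}
Let $a=(a_x)\in\R[F]^\X$ and $H\in\g$. The vector field with components $\Ad(a_x)H$ has divergence $\langle c(\beta),H\rangle$, where
\[
\beta=\sum_{x\in\X}\sum_{g\in F}a_x(g)\,g^{-1}(\partial_xg)g.
\]
We have $\|\beta\|_1\leq\len(a)\|a\|_1$ and $\len(\beta)\leq 3\,\len(a)$.
\end{lemma}
\begin{proof}
By (\ref{eq:derivative}), $D_{x,Y}\Ad(g)H=[\Ad(\partial_xg)Y,\Ad(g)H]$. Using the invariance of the inner product, the divergence is
\[
\sum_{x,g,i}a_x(g)\left\langle T_i,[\Ad(\partial_xg)T_i,\Ad(g)H]\right\rangle
=\sum_{x,g}a_x(g)\left\langle c(\partial_xg),\Ad(g)H\right\rangle,
\]
which equals $\langle c(\beta),H\rangle$. The bounds hold because $\partial_xg$ is a signed sum of at most $|g|$ prefixes of $g$.
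\end{proof}

By (\ref{eq:derivative}), this vector field moves $v(U)$ in the direction $\Ad(b)H$, where $b=\sum_x(\partial_xv)a_x$. The next lemma shows that $b$ determines the coefficients of $\beta$ on the nontrivial elements of $\langle v\rangle$, and that these coefficients vanish when $b=1$.

\begin{lemma}
\label{lem:axis}
Let $v\neq 1$, let $a$ and $\beta$ be as in Lemma~\ref{lem:div}, and let $b=\sum_x(\partial_xv)a_x$. Then for $j\geq 1$,
\[
\beta(v^j)=\sum_{s>j}b(v^s),\qquad\beta(v^{-j})=-\sum_{s\geq j}b(v^{-s}).
\]
\end{lemma}
\begin{proof}
Define a linear functional on $1$-chains by $\omega(h,x)=a_x(h^{-1})$. It has finite support, so it may also be applied to rays. From the definition of the Fox derivative,
\begin{equation}
\label{eq:omega}
b(g)=\omega\left([g^{-1},g^{-1}v]\right).
\end{equation}
For $\gamma\neq 1$, we substitute $h=g^{-1}$ and translate by $h$ to obtain
\[
\beta(\gamma)=\sum_{x,g}a_x(g)\left\langle(g\gamma g^{-1},x),[1,g]\right\rangle
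=-\sum_{x,h}\omega(h,x)\left\langle(\gamma h,x),[1,h]\right\rangle.
\]

Let $h'$ be the projection of $h$ onto the axis of $\gamma$. Every vertex of the ray $[h,\gamma^{-\infty})$ projects either to $h'$ or to a point beyond $h'$ in the direction of $\gamma^{-\infty}$. The vertex $\gamma h$ projects to $\gamma h'$, which lies in the opposite direction. So the edge $(\gamma h,x)$ is not on this ray, and
\[
\left\langle(\gamma h,x),[1,h]\right\rangle=\left\langle(\gamma h,x),[1,\gamma^{-\infty})\right\rangle=\left\langle(h,x),[\gamma^{-1},\gamma^{-\infty})\right\rangle.
\]
Thus $\beta(\gamma)=-\omega\left([\gamma^{-1},\gamma^{-\infty})\right)$.

As a chain, this ray is $\sum_{s\geq j}[v^{-s},v^{-s-1}]$ when $\gamma=v^j$, and $\sum_{s\geq j}[v^s,v^{s+1}]$ when $\gamma=v^{-j}$. Both formulas now follow from (\ref{eq:omega}).
\end{proof}

The remaining terms of $c(\beta)$ will be made small by averaging over conjugation by $v$. This is where we use the topological expansion.

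\begin{proposition}
\label{prop:average}
Let $v\in F$ not be a power, and let $m=\lfloor N^{1/9}\rfloor$. For $N$ sufficiently large, and for every $\gamma\notin\langle v\rangle$ with $|\gamma|\leq m$,
\[
\E\left|\frac1m\sum_{s=0}^{m-1}\Ad(v^s)c(\gamma)\right|\leq C|\gamma|^2N^{4/9}.
\]
The constant and the threshold for $N$ depend only on $F$ and $v$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:compare}, we may take $U$ to be Haar-distributed in $K^\X$. By (\ref{eq:c}), the average is a combination, with bounded coefficients, of at most four terms
\[
\frac{\tau}{m}\sum_{s=0}^{m-1}\eta_s(U),\qquad\eta_s=v^s\eta v^{-s},
\]
where $\eta\in\{\gamma^{\pm 1},\gamma^{\pm 2}\}$ and $\tau$ is either $1$ or $\Tr\,\gamma^{\pm 1}(U)$. By Lemma~\ref{lem:free}, $\eta\notin\langle v\rangle$ and the $\eta_s$ are distinct.

The expected squared norm of such a term is
\[
\frac Nm\,\E|\tau|^2+\frac1{m^2}\sum_{s\neq s'}\E\left(\tau\overline{\tau}\,\Tr\,(\eta_s\eta_{s'}^{-1})(U)\right).
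\]
Each expectation in the sum involves at most three nontrivial words, of total length at most $Cm$. For large $N$ we have $128(Cm)^8\leq N$, so Proposition~\ref{prop:moments} bounds it by $Cm^6$. Likewise $\E|\tau|^2\leq C|\gamma|^4$. The total is at most $C|\gamma|^4N^{8/9}$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{Words Which Are Not Powers}
\label{sec:words}

We would like vector fields which move each word in any prescribed direction while fixing the others. This amounts to finding a right inverse of the matrix of Fox derivatives. Directions which only conjugate a word cost nothing, so it is enough to invert this matrix after averaging over the powers of each word. Lemma~\ref{lem:powers} shows that two averages of this kind have a small product unless the words commute. Lemma~\ref{lem:inverse} then gives an approximate inverse whose error has arbitrarily small operator norm, while its norm $\|\cdot\|_1$ stays bounded. This allows us to sum the Neumann series to negligible error at the cost of only a small power of $N$ in $\|\cdot\|_1$.

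For $u\in F$ and an integer $L\geq 1$, let $\Pi_u=\frac1L\sum_{s=0}^{L-1}u^s$.

\begin{lemma}
\label{lem:powers}
If $u$ and $v$ do not commute, then $\|\lambda(\Pi_u\Pi_v)\|\leq 2L^{-1/2}$.
\end{lemma}
\begin{proof}
The elements $u$ and $v$ are free generators of $\langle u,v\rangle$, and $\lambda$ restricts to a multiple of the regular representation of this subgroup. We may therefore work in $\ell^2(\langle u,v\rangle)$.

Let $E_u$ project onto the span of the reduced words in $u$ and $v$ which do not begin with $u^{\pm 1}$, and define $E_v$ in the same way. Each coset $\langle u\rangle g$ contains exactly one such word, so $\|\lambda(\Pi_u)E_u\|=L^{-1/2}$. Similarly $\|E_v\lambda(\Pi_v)\|=L^{-1/2}$. The result follows on inserting $I=E_u+(I-E_u)E_v$ between the two factors.
\end{proof}

\begin{definition}
We call words $w_1,\ldots,w_k$ in $x_1,\ldots,x_r$ \emph{separated} if none is a power, and $w_j$ is not conjugate to $w_l$ or $w_l^{-1}$ for $j\neq l$.
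\end{definition}

Until Theorem~\ref{thm:main}, we fix separated words $w_1,\ldots,w_k$, and assume that each is cyclically reduced and begins with a generator rather than an inverse. We let
\[
\X=\{x_1,\ldots,x_r,t_1,\ldots,t_k\},\qquad v_j=t_jw_jt_j^{-1},\qquad M=k\sum_j|w_j|.
\]
Let $J$ be the $k\times\X$ matrix with entries $\partial_xv_j$.

\begin{lemma}
\label{lem:inverse}
For every $\theta>0$ there are matrices $a$ and $R$ over $\R[F]$, independent of $N$, such that
\[
Ja=I-R,\qquad\|R\|_1\leq M,\qquad\|\lambda(R)\|\leq\theta,
\]
and such that $\|\Ad(R)\|\leq\theta$ outside a subset of $\Omega$ of probability at most $Ce^{-c_0N}$.
\end{lemma}
\begin{proof}
Let $y_l$ be the first letter of $w_l$. Let $a^0$ be the $\X\times k$ matrix with $t_l^{-1}$ in position $(y_l,l)$ for each $l$, and zeros elsewhere. Then
\[
(Ja^0)_{jl}=t_j(\partial_{y_l}w_j)t_l^{-1}.
\]
The first letter of $w_l$ contributes $1$ to the $l$th diagonal entry, so we write $Ja^0=I+S$. The matrix $S$ is a signed sum of at most $M$ terms. A term in position $(j,l)$ has the form $g=t_jzt_l^{-1}$, where $z$ is a prefix of $w_j$.

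We claim that $g^{-1}v_jg$ does not commute with $v_l$, or equivalently that $z^{-1}w_jz$ does not commute with $w_l$. For $j\neq l$ this follows from Lemma~\ref{lem:free}, since the words are separated. For $j=l$, the prefix $z$ is nonempty. It is not all of $w_l$, because a cyclically reduced word beginning with $y_l$ does not finish with $y_l^{-1}$. So $z\notin\langle w_l\rangle$, and Lemma~\ref{lem:free} applies again.

Let $\Pi$ be the diagonal matrix with entries $\Pi_{v_j}$, and let $R=-\Pi S\Pi$. Then $\|R\|_1\leq M$ for every $L$. By the claim and Lemma~\ref{lem:powers}, each term of $R$ satisfies $\|\lambda(\Pi_{v_j}g\Pi_{v_l})\|\leq 2L^{-1/2}$. We choose $L$ so that $3ML^{-1/2}\leq\theta/2$, which gives $\|\lambda(R)\|\leq\theta$.

Applying Theorem~\ref{thm:strong} to each term, and then Lemma~\ref{lem:compare}, we find that $\|\Ad(R)\|\leq\theta/2$ with probability tending to one on $\Omega$. The function $\|\Ad(R)\|$ is Lipschitz with a constant independent of $N$, so the stated probability bound follows from Theorem~\ref{thm:curvature}.

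It remains to find $a$. We have $\partial_{t_l}v_j=\delta_{jl}(1-v_j)$, and $1-\Pi_{v_j}$ is divisible by $1-v_j$ in $\R[v_j]$. Placing the quotients in positions $(t_j,j)$ gives a matrix $Q$ with $JQ=I-\Pi$. Let
\[
a=a^0\Pi-Q(I+S)\Pi+Q(I+\Pi).
\]
Then $Ja=\Pi(I+S)\Pi+I-\Pi^2=I-R$.
\end{proof}

\begin{example}
For $w_1=xyx^{-1}y^{-1}$ we have $\partial_xw_1=1-xyx^{-1}$. The matrix $S$ has a single term, and $\|\lambda(R)\|\leq 2L^{-1/2}$. For the power $x^2$, on the other hand, the derivative is $1+x$. The term $x$ commutes with the word, and the same construction gives $\|\lambda(R)\|=1$ for every $L$.
\end{example}

Let $W=(v_1(U),\ldots,v_k(U))$. This takes values in a product $\Omega'$ of $k$ cosets of $G$, whose tangent spaces we identify with $\g^k$. By (\ref{eq:derivative}), the differential of $U\mapsto W$ is $\Ad(J)$. We call a function on $\Omega'$ \emph{invariant} if it is unchanged when any one coordinate is conjugated by an element of $G$.

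\begin{proposition}
\label{prop:parts}
For $N$ sufficiently large, there are functions $\psi:\Omega\to[0,1]$ and $Z:\Omega\to\g^k$ with
\[
\mathbb{P}(\psi\neq 1)\leq Ce^{-c_0N},\qquad\E|Z|\leq CN^{9/20},
\]
such that for every smooth invariant function $\phi$ on $\Omega'$,
\[
\E\left(\psi\,\Delta\phi(W)\right)=-\E\left\langle Z,\nabla\phi(W)\right\rangle.
\]
\end{proposition}
\begin{proof}
Fix $\theta\leq 1/4$ so small that $\log(1/2\theta)\geq 600\log M$, and take $a$ and $R$ from Lemma~\ref{lem:inverse}. Let $\psi$ be the function of $\|\Ad(R)\|$ which is $1$ up to $\theta$, is $0$ from $2\theta$ on, and is linear in between. It is Lipschitz with $|\nabla\psi|\leq C$, and $\mathbb{P}(\psi\neq 1)\leq Ce^{-c_0N}$.

On the open set where $\|\Ad(R)\|<1$, which contains the support of $\psi$, let
\[
X=\Ad(a)\left(I-\Ad(R)\right)^{-1}=\sum_{n\geq 0}\Ad(aR^n):\g^k\to\g^\X.
\]
Then $\Ad(J)X=I$, and $\|X\|\leq C$ on the support of $\psi$. Define $\Xi\in\g^k$ by $\dv(XH)=\langle\Xi,H\rangle$ for $H\in\g^k$. The derivative of $\phi(W)$ along the vector field $XH$ is $(D_H\phi)(W)$, so integration by parts on $\Omega$ gives
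\[
\E\left(\psi\,(D_H\phi)(W)\right)=-\E\left(\phi(W)\left\langle\psi\,\Xi+X^*\nabla\psi,H\right\rangle\right)
\]
for every smooth $\phi$. Replacing $\phi$ by $D_H\phi$ and summing over an orthonormal basis of $\g^k$, we get
\[
\E\left(\psi\,\Delta\phi(W)\right)=-\E\left\langle\psi\,\Xi+X^*\nabla\psi,\nabla\phi(W)\right\rangle.
\]

Conjugating the $l$th coordinate by $e^{sY}$ moves it in the direction $Y-\Ad(v_l)Y$. If $\phi$ is invariant, it follows that the $l$th component of $\nabla\phi(W)$ is fixed by $\Ad(v_l)$. The required identity therefore holds with
\[
Z_l=\mathcal{A}_l\left(\psi\,\Xi+X^*\nabla\psi\right)_l,\qquad\mathcal{A}_l=\frac1m\sum_{s=0}^{m-1}\Ad(v_l^s),
\]
where $m=\lfloor N^{1/9}\rfloor$. The operators $\mathcal{A}_l$ are contractions and $|X^*\nabla\psi|\leq C$. So it remains to bound $\E\left(\psi|\mathcal{A}_l\Xi_l|\right)$.

Let $q=\lceil 3\log N/\log(1/2\theta)\rceil$, so that
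\[
(2\theta)^q\leq N^{-3},\qquad M^q\leq MN^{1/200}.
\]
We split the series for $X$ at $n=q$.

Consider first the terms with $n\geq q$. The derivatives of $\Ad(a)$ and $\Ad(R)$ in any unit direction have operator norm at most $C$. On the support of $\psi$, the derivative of $\Ad(aR^n)$ in a unit direction thus has norm at most $C(n+1)(2\theta)^n$. Since $\dim\Omega\leq CN^2$, these terms together contribute at most $CN^2q(2\theta)^q\leq C$ to $|\Xi|$.

The other terms sum to $\Ad(A)$, where $A=\sum_{n<q}aR^n$. We have
\[
JA=I-R^q,\qquad\len(A)\leq C\log N,\qquad\|A\|_1\leq CN^{1/200}\log N.
\]
By Lemma~\ref{lem:div}, applied to the $l$th column of $A$, they contribute $c(\beta)$ to $\Xi_l$, where
\[
\len(\beta)\leq C\log N,\qquad\|\beta\|_1\leq CN^{1/200}(\log N)^2.
\]

We apply Lemma~\ref{lem:axis} with $v=v_l$ and $b=1-(R^q)_{ll}$. For $s\neq 0$ we have $|b(v_l^s)|\leq\|\lambda(R)\|^q\leq N^{-3}$, and this coefficient vanishes unless $|s|\leq C\log N$. Hence $|\beta(v_l^j)|\leq CN^{-3}\log N$ for $j\neq 0$, and at most $C\log N$ of these coefficients are nonzero. Since $c(1)=0$ and $|c(\gamma)|\leq 2N^{3/2}$, the part of $\beta$ supported on $\langle v_l\rangle$ contributes at most $C$ to $|\Xi_l|$.

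For each remaining $\gamma$ in the support of $\beta$, Proposition~\ref{prop:average} gives $\E|\mathcal{A}_lc(\gamma)|\leq CN^{4/9}(\log N)^2$. Summing over $\gamma$, we obtain
\[
\E|Z|\leq CN^{4/9+1/200}(\log N)^4\leq CN^{9/20}.\qedhere
\]
\end{proof}

In the following, $w(d)$ is the value of the word $w$ at the scalars $d_1,\ldots,d_r$, and $d_{\mathrm{TV}}$ is the total variation distance.

\begin{theorem}
\label{thm:main}
Let $w_1,\ldots,w_k$ be words in $x_1,\ldots,x_r$. Suppose that none is a power, and that no two are conjugate up to inversion. Then there is a constant $C$, depending only on these words, with the following property.

Let $K$ be $O(N)$ or $U(N)$, and let $d_1,\ldots,d_r$ be any values of the determinant on $K$. Let $U_i$ be uniformly distributed on $K_{d_i}$, let $V_1,\ldots,V_k$ be Haar-distributed in $K$, and let all of these matrices be independent. Then the joint law $\mu$ of the matrices $V_jw_j(U)V_j^{-1}$ satisfies
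\[
d_{\mathrm{TV}}\left(\mu,\ \sigma_{w_1(d)}\otimes\cdots\otimes\sigma_{w_k(d)}\right)\leq CN^{-1/20}.
\]
\end{theorem}
\begin{proof}
Conjugating a word does not change $\mu$. Inverting a word applies the same bijection to both measures. We may therefore assume that each $w_j$ is cyclically reduced and begins with a generator. We may also assume that $N$ is large, and condition on the determinants of the $V_j$. Taking $U_{t_j}=V_j$, we are in the setting of Proposition~\ref{prop:parts}, and we must compare the law of $W$ with the uniform measure $\sigma$ on $\Omega'$.

Both measures are unchanged by conjugating any coordinate by an element of $G$. It is therefore enough to bound $|\E f(W)-\sigma(f)|$ for smooth invariant $f$ with $|f|\leq 1$. The functions $P_tf$ are also invariant, and $f-\sigma(f)=-\int_0^\infty\Delta P_tf\,dt$. By Proposition~\ref{prop:parts} and Theorem~\ref{thm:curvature},
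\begin{align*}
\left|\E\left(\psi\,(f(W)-\sigma(f))\right)\right|
&=\left|\int_0^\infty\E\left\langle Z,\nabla P_tf(W)\right\rangle dt\right|\\
&\leq\E|Z|\int_0^\infty\left(\frac{\kappa}{e^{2\kappa t}-1}\right)^{1/2}dt
=\frac{\pi\,\E|Z|}{2\sqrt{\kappa}}.
\end{align*}
Since $\kappa=N/8$, this is at most $CN^{-1/20}$. Removing the factor $\psi$ changes the expectation by at most $2\,\mathbb{P}(\psi\neq 1)\leq Ce^{-c_0N}$.
\end{proof}

The law of a single word is already invariant under conjugation by $K$, so for $k=1$ the matrix $V_1$ may be omitted. Taking all $d_i=1$, or averaging over the $d_i$, gives the first corollary.

\begin{corollary}
\label{cor:single}
Let $w$ not be a power, and evaluate it at independent Haar-distributed elements of $SO(N)$ or $SU(N)$. Then its law is within $CN^{-1/20}$ of the Haar measure in total variation. In particular, the image of the word map has Haar measure at least $1-CN^{-1/20}$.

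The same holds on $O(N)$ if some generator has odd exponent sum in $w$, and on $U(N)$ if some generator has nonzero exponent sum. In the remaining cases, $w(U)$ has determinant one, and the same bound holds with the Haar measure on $SO(N)$ or $SU(N)$ respectively.
\end{corollary}

This determines the asymptotic law of every nontrivial word.

\begin{corollary}
\label{cor:powers}
Let $w=u^p$, where $p\geq 1$ and $u$ is not a power. On $SO(N)$ or $SU(N)$, the law of $w(U)$ is within $CN^{-1/20}$ of the law of the $p$th power of a Haar-distributed matrix. Its total variation distance from the Haar measure tends to zero if and only if $p=1$.
\end{corollary}
\begin{proof}
Applying the $p$th power map does not increase total variation distance, so the first statement follows from Corollary~\ref{cor:single}. The trace of the $p$th power of a Haar-distributed matrix converges to a real or complex Gaussian variable of variance $p$ \cite{DS,DE}. This is proven there for $O(N)$ and $U(N)$, and moments of fixed order are the same on $SO(N)$ and $SU(N)$ once $N$ is large. For $p\geq 2$ the limit differs from the one for $p=1$.
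\end{proof}

\begin{corollary}
Evaluate $w_1,\ldots,w_k$ at the same independent Haar-distributed elements of $SO(N)$ or $SU(N)$. The total variation distance between the joint law of their spectra and that of $k$ independent Haar-distributed matrices tends to zero if and only if the words are separated.
\end{corollary}
\begin{proof}
Sufficiency follows from Theorem~\ref{thm:main}, since conjugation preserves spectra. A power is excluded by the trace calculation in Corollary~\ref{cor:powers}, or trivially if it is the identity. If two of the words are conjugate up to inversion, their spectra are equal or complex conjugate. For independent Haar-distributed matrices this has probability zero.
\end{proof}

\begin{corollary}
Let $w$ not be a power, let the $U_i$ be independent and Haar-distributed in $U(N)$, and let $\zeta$ be an independent uniform phase. Every limit theorem in distribution or in probability for the circular unitary ensemble holds for $\zeta\,w(U)$. In particular, its eigenvalue angles, rescaled to unit mean spacing, converge to the sine process. The phase may be omitted if some generator has nonzero exponent sum in $w$.
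\end{corollary}

\end{document}
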